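\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fr}{\mathfrak}
\newcommand{\Lnc}{L_{\mathrm{nc}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{covol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Stationary measures on homogeneous spaces with non-discrete stabilizers, and equidistribution in the space of rank $r$ sublattices of $\R^d$}
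\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random walk driven by a compactly supported Zariski dense probability measure $\mu$ on the space $X_{r,d}$ of homothety classes of rank $r$ discrete subgroups of $\R^d$. For all $1\le r<d$ we show that there is exactly one stationary measure, and that $\mu^{*n}*\delta_x$ converges to it for every starting point $x$, without Ces\`aro averaging. Uniqueness was proved for $X_{2,3}$ by Sargent and Shapira. More generally, we classify the stationary measures on $G/H$ for every non-compact simple Lie group $G$ and every proper closed non-discrete subgroup $H$. They exist if and only if $H$ has finite covolume in a parabolic subgroup $Q$, and the ergodic ones are then the finitely many components of the natural lift of the Furstenberg measure. The proof is an exponential drift argument applied to two points lying in different fibres of $G/H\to G/Q$.
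\end{abstract}

\section{Introduction}

\subsection{The set-up and the main result}

This paper concerns the distribution of orbits in the moduli spaces of discrete subgroups of $\R^d$. For a lattice in $\SL(3,\R)$ acting on subgroups of rank two, Bersudsky and Xing \cite{BXa} found the limiting distribution of every orbit along norm balls; see \cite{BXb,BS} for higher dimensions. These results rely on the acting group having finite covolume. They were motivated by the problem, introduced by Sargent and Shapira \cite{SS}, of describing random walks by an arbitrary Zariski dense group. We solve that problem in all ranks and dimensions.

An \emph{$r$-lattice} in $\R^d$ is the $\Z$-span of $r$ linearly independent vectors. Let $X_{r,d}$ be the space of $r$-lattices up to scaling, and let
$$\pi:X_{r,d}\to\Gr_r(\R^d)$$
send a lattice to the subspace it spans. The fibre over $V$ is a copy of $X_r=\SL(r,\R)/\SL(r,\Z)$, and it carries a unique $\GL(V)$-invariant probability measure $m_V$. The \emph{shape} of an $r$-lattice is its class up to scaling and isometries. We write $m_r$ for the measure on the space of shapes induced by the invariant probability measure on $X_r$.

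A probability measure $\mu$ on $\SL(d,\R)$ is \emph{Zariski dense} if its support generates a Zariski dense subgroup. A \emph{stationary measure} is a probability measure $\nu$ with $\mu*\nu=\nu$. The Grassmannian carries a unique stationary measure $\bar\nu$, the Furstenberg measure. Its \emph{natural lift} is
$$\tilde\nu=\int_{\Gr_r(\R^d)}m_V\,d\bar\nu(V).$$

\begin{theorem}\label{thm:lattices}
Let $1\le r<d$ and let $\mu$ be a compactly supported Zariski dense probability measure on $\SL(d,\R)$.
\begin{enumerate}
\item The natural lift $\tilde\nu$ is the only stationary measure on $X_{r,d}$.
\item For every $x\in X_{r,d}$ we have $\mu^{*n}*\delta_x\to\tilde\nu$ in the weak-$*$ topology. The convergence is uniform for $x$ in compact sets.
\item For every $x\in X_{r,d}$ and $\mu^{\otimes\mathbb N}$-almost every $(g_1,g_2,\dots)$, we have $\frac1n\sum_{j=1}^n\delta_{g_j\cdots g_1x}\to\tilde\nu$.
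\end{enumerate}
\end{theorem}

For $X_{2,3}$, parts 1 and 3 and the Ces\`aro version of part 2 are the main theorem of \cite{SS} in the Zariski dense case. Part 2 appears to be new there as well.

A Zariski dense semigroup has a unique minimal closed invariant set in each flag variety, called its \emph{limit set}.

\begin{corollary}\label{cor:shapes}
Let $1\le r<d$.
\begin{enumerate}
\item Let $\Gamma\subset\SL(d,\R)$ be a Zariski dense subsemigroup. Every $\Gamma$-orbit closure in $X_{r,d}$ contains all the lattices whose span lies in the limit set of $\Gamma$. In particular, the shapes along every orbit are dense.
\item Let $\mu$ be a finitely supported Zariski dense probability measure on $\SL(d,\Z)$, and let $\Lambda\subset\Z^d$ be a primitive $r$-lattice. If $g$ has law $\mu^{*n}$, then the span of $g\Lambda$, the shape of $g\Lambda$ and the shape of $\Z^d\cap(g\Lambda)^\perp$ converge jointly in law to $\bar\nu\otimes m_r\otimes m_{d-r}$.
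\end{enumerate}
\end{corollary}

\subsection{Connection to homogeneous dynamics: arbitrary closed subgroups}

From now on $G$ is the identity component of a real linear algebraic group whose Lie algebra is simple and non-compact, and $\mu$ is a compactly supported Zariski dense probability measure on $G$.

Let $Q\ne G$ be a parabolic subgroup. A closed subgroup $H\subset Q$ has \emph{finite covolume} in $Q$ if $Y=Q/H$ carries a $Q$-invariant probability measure $m_Y$. The space $X=G/H$ is then a bundle over $G/Q$ whose fibre $gY$ carries the measure $gm_Y$. Integrating these measures against the Furstenberg measure on $G/Q$ gives a stationary measure $\tilde\nu$, again called the natural lift. The space $X_{r,d}$ is of this form. Our classification says that there are no other examples.

\begin{theorem}\label{thm:class}
Let $H$ be a closed subgroup of $G$ that is not Zariski dense.
\begin{enumerate}
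\item The space $G/H$ carries a stationary measure if and only if $H$ has finite covolume in a proper parabolic subgroup $Q$.
\item In that case the ergodic stationary measures are exactly the ergodic components of $\tilde\nu$. Their number is at most the number of connected components of $Q/H$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:equi}
Suppose that $H$ has finite covolume in a proper parabolic subgroup $Q$ and that $Q/H$ is connected. Then the three assertions of Theorem \ref{thm:lattices} hold on $G/H$. Moreover, every orbit closure of a Zariski dense subsemigroup of $G$ contains the preimage of its limit set in $G/Q$.
\end{theorem}

The Zariski closure of $H$ normalizes the Lie algebra of $H$, so Theorem \ref{thm:class} applies to every proper closed subgroup that is not discrete. Discrete subgroups are the subject of the work of Benoist and Quint \cite{BQ11,BQ13} on lattices, and of its extension by Eskin and Lindenstrauss \cite{EL}. Theorem \ref{thm:class} supplies the remaining homogeneous spaces of $G$.

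Several cases were known. Guivarc'h and Raugi \cite{GR} treated isometric extensions of flag varieties, and Benoist and Quint \cite{BQ14} treated algebraic subgroups $H$. Sargent and Shapira treated $X_{2,3}$ and named the spaces $X_{r,d}$ and more general bundles as the next step. Gorodnik, Li and Sert \cite{GLS} studied such bundles when the Zariski closure of the walk is a copy of $\SL(2,\R)$, and left general acting groups open. For convergence without averaging on quotients by lattices, see \cite{Ben,BH}. The oriented space studied in \cite{BXa} has fibres with two components, so it carries at most two ergodic stationary measures.

\subsection{An invariance theorem for the limit measures}

Fix an Iwasawa decomposition $G=KAU$. Let $M$ be the centralizer of $A$ in $K$, and put $Z=MA$ and $P=ZU$. Lie algebras are denoted by the corresponding gothic letters, and identity components by a superscript $\circ$.

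Let $P\subset Q\ne G$ be a parabolic subgroup, with unipotent radical $U_Q$ and Levi factor $L\supset Z$. Write $\fr l=\fr l_{\rm nc}\oplus\fr c$, where $\fr l_{\rm nc}$ is the sum of the non-compact simple ideals, and $\fr c\subset\fr z$ is the sum of the centre and the compact simple ideals. Let $\Lnc$ be the connected subgroup with Lie algebra $\fr l_{\rm nc}$, and let $A_Q$ be the subgroup of $A$ central in $L$. We call a closed subgroup $H$ \emph{admissible} if
$$U_Q\subset H\subset Q\quad\text{and the Zariski closure of $H$ contains }\Lnc.$$
No finiteness of volume is assumed. Put $X=G/H$ and $Y=Q/H\subset X$.

Let $B=(\supp\mu)^{\mathbb N}$, with the measure $\beta=\mu^{\otimes\mathbb N}$ and the shift $T$. Let $\xi:B\to G/P$ be the Furstenberg boundary map, so that $\xi(b)=b_1\xi(Tb)$. A measurable family $(\nu_b)_{b\in B}$ of probability measures on $X$ is \emph{coherent} if, almost everywhere:
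\begin{enumerate}
\item[(i)] $\nu_b$ is carried by the fibre $kY$, where $k\in K$ satisfies $kP=\xi(b)$;
\item[(ii)] for each $n$ there is a measurable family $(\nu^n_b)$ with $\nu_b=b_1\cdots b_n\,\nu^n_{T^nb}$;
\item[(iii)] the measures $\int\nu^n_b\,d\beta(b)$, $n\ge0$, form a tight set.
\end{enumerate}
The limit measures $\lim_nb_1\cdots b_n\nu$ of a stationary measure $\nu$ form a coherent family. So do those attached to any limit point of $\mu^{*n}*\delta_x$, once escape of mass is excluded. All the results above will be deduced from the following one.

\begin{theorem}\label{thm:inv}
Let $H$ be admissible and let $(\nu_b)$ be coherent. For almost every $b$ and every $k\in K$ with $kP=\xi(b)$, the measure $k^{-1}\nu_b$ on $Y$ is $Q^\circ$-invariant.
\end{theorem}

\subsection{Structure of the paper and further work}

\begin{itemize}
\item Section \ref{sec:est} contains the estimates on random products.
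\item Section \ref{sec:drift} produces unipotent invariance. We use the exponential drift of \cite{BQ11}, with conditioning by the local limit theorem as in \cite{BQ13}. In \cite{BQ11,BQ13,SS} the two drifting points lie in the support of one limit measure, and one must first show that these measures are not concentrated on certain leaves. We take the two points in different fibres, found by the pigeonhole principle. The separation of the fibres forces them to drift apart, so this preliminary step disappears. Different pasts are also compared in \cite{EL,GLS}. Our argument needs a Lusin set at one time only, which is why it applies to all coherent families.
\item Section \ref{sec:inv} proves Theorem \ref{thm:inv}. Ratner's theorem gives invariance under the non-compact simple factors of $L$. A cross-ratio argument, close in spirit to \cite{GR,GLS}, handles the remaining directions.
\item Section \ref{sec:main} deduces the other results. It uses the algebraic lemmas of Appendix \ref{app:alg} and a height function constructed in Appendix \ref{app:height}.
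\end{itemize}
We obtain no rate of convergence, and we do not treat measures with unbounded support or norm ball averages for thin groups.

\section{Estimates for random products}\label{sec:est}

Let $U^-$ and $U_Q^-$ be the groups opposite to $U$ and $U_Q$, and put $P^-=ZU^-$. For $g\in G$ and $k\in K$, the Iwasawa decomposition of $gk$ is written
$$gk=(g\cdot k)\,p(g,k),\qquad p(g,k)=e^{\sigma(g,k)}u(g,k)\in AU.$$
This defines an action of $G$ on $K$ that commutes with right multiplication by $M$, and $p(g'g,k)=p(g',g\cdot k)p(g,k)$. The vector $\sigma(g,k)\in\fr a$ depends only on $g$ and $kP$. The letters $c,C$ denote positive constants that may change from line to line.

We use three results on random products, all proved in \cite{BQ16}.

\smallskip\noindent\textbf{(R1)} There is a unique stationary measure $\nu_F$ on $G/P$. It vanishes on proper algebraic subvarieties, $\mu^{*n}*\delta_\xi\to\nu_F$ uniformly in $\xi$, and $b_1\cdots b_n\nu_F\to\delta_{\xi(b)}$ almost surely. The attracting fixed points of the loxodromic elements of the semigroup generated by $\supp\mu$ are dense in $\supp\nu_F$. The same holds for the inverse walk on $G/P^-$. We denote its stationary measure by $\nu_F^-$, and define $\eta(a)$ by $a_1^{-1}\cdots a_n^{-1}\nu_F^-\to\delta_{\eta(a)}$.

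\smallskip\noindent\textbf{(R2)} There is a vector $\sigma_\mu\in\fr a$ with $\alpha(\sigma_\mu)>0$ for all positive roots $\alpha$, such that $\sigma$ is continuously cohomologous to a cocycle of mean $\sigma_\mu$ at every point. Since $\mu$ has compact support, Azuma's inequality gives
\begin{equation}\label{eq:azuma}
\mu^{*n}\{g:\|\sigma(g,k)-n\sigma_\mu\|\ge s\}\le Ce^{-cs^2/n}\qquad(k\in K,\ s\ge0).
\end{equation}

\noindent\textbf{(R3)} (Local limit theorem for the Iwasawa cocycle.) There is a non-degenerate Gaussian law on $\fr a$, centred at $0$, whose $n$-th convolution power has a density $\mathcal G_n$ with the following property. For every cube $I\subset\fr a$ and every $D>0$,
$$\mu^{*n}\{g:\sigma(g,k)-n\sigma_\mu\in v+I\}=(1+o(1))\,|I|\,\mathcal G_n(v),$$
uniformly for $k\in K$ and $\|v\|\le\sqrt{Dn\log n}$.

\smallskip
Fix a closed cube $I$ centred at $0$. Fix $D$ so large that the bound \eqref{eq:azuma} is summable for $s=\frac12\sqrt{Dn\log n}$. We call $t\in\fr a$ \emph{$n$-moderate} if $\|t+n\sigma_\mu\|\le\sqrt{Dn\log n}$. Put
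$$\varpi_n(k,t)=\mu^{*n}\{g:t+\sigma(g,k)\in I\}.$$
By (R3), uniformly for $n$-moderate $t$, $k,k'\in K$, $0\le j\le\log^2n$ and $\|t'-t\|=O(\log^2n)$, we have as $n\to\infty$
\begin{equation}\label{eq:ratio}
\varpi_n(k,t)\ge n^{-C},\qquad \varpi_{n-j}(k',t')/\varpi_n(k,t)\to1.
\end{equation}

\begin{lemma}\label{lem:uinf}
For $a\in B$ and $k\in K$ put $g_n=a_n\cdots a_1$, $\sigma_n=\sigma(g_n,k)$ and $u_n=u(g_n,k)$. Almost surely $u_n$ has a limit $u_\infty$, and $ku_\infty^{-1}P^-=\eta(a)$. Outside a set of measure $O(e^{-cj})$, uniformly in $k$, we have
$$\alpha(\sigma_n)\ge cn,\qquad\dist(u_n,u_\infty)=O(e^{-cn})$$
for all $n\ge j$ and all positive roots $\alpha$.
\end{lemma}

\begin{proof}
The bound on $\alpha(\sigma_n)$ follows from \eqref{eq:azuma}. The cocycle relation gives $u_{n+1}u_n^{-1}=e^{-\sigma_n}u'e^{\sigma_n}$ with $u'$ in a fixed compact subset of $U$. So $u_n$ converges at the stated rate in a right invariant metric. Next, $g_n^{-1}=ku_n^{-1}e^{-\sigma_n}(g_n\cdot k)^{-1}$. The elements $e^{-\sigma_n}$ contract the open cell $UP^-/P^-$ to the point $P^-$, and every translate of $\nu_F^-$ gives this cell full measure. Along a subsequence for which $g_n\cdot k$ converges, $g_n^{-1}\nu_F^-$ therefore tends to the Dirac mass at $ku_\infty^{-1}P^-$.
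\end{proof}

\begin{lemma}\label{lem:angles}
Let $\mathcal E$ be a finite-dimensional normed space of vector-valued polynomial maps on $U$, and let $\epsilon>0$. There are a compact set $O\subset U$ and $c>0$ such that, for all large $n$, all $k\in K$ and all $E\in\mathcal E$, the event
$$u(g,k)\in O,\qquad\|E(u(g,k))\|\ge c\|E\|$$
has $\mu^{*n}$-probability at least $1-\epsilon$. The same holds when $g$ is conditioned on $t+\sigma(g,k)\in I$, uniformly for $n$-moderate $t$.
\end{lemma}

\begin{proof}
Let $\theta_k$ be the law of $u_\infty$. By Lemma \ref{lem:uinf} and (R1), it depends continuously on $k$ and gives no mass to the zero set of a non-zero polynomial. By compactness of $K$ and of the unit sphere of $\mathcal E$, it suffices to show that the law of $u(g,k')$ tends to $\theta_k$ as $n\to\infty$ and $k'\to k$. Without conditioning, this is Lemma \ref{lem:uinf}.

For the conditioned law, put $j=\lfloor\log^2n\rfloor$ and write $g=g''g'$, where $g'$ is the product of the first $j$ steps. The conditional law of $g'$ has density
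$$\varpi_{n-j}\big(g'\cdot k',\,t+\sigma(g',k')\big)/\varpi_n(k',t)=1+o(1)$$
with respect to $\mu^{*j}$. Moreover, $u(g,k')$ is within $O(e^{-cj})$ of $u(g',k')$ outside an event of unconditional probability $O(e^{-cj})=o(\varpi_n(k',t))$. This proves the convergence.
\end{proof}

\begin{lemma}\label{lem:stable}
Suppose that $u(g,k)$ lies in a compact set $O$ and that $\alpha(\sigma(g,k))\ge-C_0$ for all positive roots $\alpha$. Then for $k'$ sufficiently near $k$,
$$\dist(g\cdot k,g\cdot k')+\|\sigma(g,k)-\sigma(g,k')\|\le C\dist(k,k').$$
The constant and the neighbourhood size depend only on $O$ and $C_0$.
\end{lemma}

\begin{proof}
Write $p(g,k)=e^\sigma u$ and $uk^{-1}k'u^{-1}\in wzU$, with $w\in U^-$ and $z\in Z$ at distance $O(\dist(k,k'))$ from $e$. Then $gk'\in(g\cdot k)(e^\sigma we^{-\sigma})z\,e^\sigma U$. The element $(e^\sigma we^{-\sigma})z$ is again at distance $O(\dist(k,k'))$ from $e$, and hence so are its Iwasawa components.
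\end{proof}

Let $W$ be an irreducible real representation of $\Lnc$, and let $\pr$ be the projection onto its highest restricted weight space along the other weight spaces. The span of an orbit of $U\cap L$ contains a non-zero fixed vector, and such vectors lie in the highest weight space. Therefore
\begin{equation}\label{eq:top}
\text{for }v\ne0,\text{ the map }u\mapsto\pr(uv)\text{ is not identically zero on }U\cap L.
\end{equation}

\begin{lemma}\label{lem:expand}
Let $W$ be a representation of $Q$ that is trivial on $A_QU_Q$ and has no non-zero $\Lnc$-fixed vector. For some $c>0$,
$$\mu^{*n}\{g:\|p(g,k)v\|\ge e^{cn}\|v\|\}\to1\quad\text{uniformly in }k\in K,\ v\in W.$$
\end{lemma}

\begin{proof}
The group $AU$ acts through $\Lnc$, so we may assume that $W$ is irreducible under $\Lnc$. Its highest weight $\chi$ is a non-zero non-negative combination of simple roots, so $\chi(\sigma_\mu)>0$. We have $\|e^\sigma uv\|\ge ce^{\chi(\sigma)}\|\pr(uv)\|$. Now apply \eqref{eq:azuma}, \eqref{eq:top} and Lemma \ref{lem:angles}.
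\end{proof}

\begin{lemma}\label{lem:analytic}
Let $\varphi$ be real analytic on a connected open subset of $G/P$ that meets $\supp\nu_F$. If $\varphi$ vanishes on $\supp\nu_F$, then $\varphi=0$. The same holds for $\nu_F^-$.
\end{lemma}

\begin{proof}
By (R1), the open set contains the attracting fixed point of a loxodromic element $g$ that maps $\supp\nu_F$ into itself. After conjugation, $g=m_0e^\zeta$ with $m_0\in M$ and $\zeta$ in the open Weyl chamber. Use the chart $v\mapsto\exp(v)P$, $v\in\fr u^-$. Group the Taylor series of $\varphi$ at $0$ into polynomials $\varphi_s$ with $\varphi_s(\Ad(e^\zeta)v)=e^{-s}\varphi_s(v)$. Suppose that $\varphi\neq0$, and let $s$ be minimal with $\varphi_s\ne0$. If $\exp(v)P\in\supp\nu_F$, then
$$0=e^{ns}\varphi(\Ad(g^n)v)\to\varphi_s(v)$$
along a sequence of integers $n\to\infty$ with $m_0^n\to e$. So $\nu_F$ is carried by a proper subvariety, contrary to (R1).
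\end{proof}

\section{The unipotent invariance of the limit measures}\label{sec:drift}

Fix an admissible subgroup $H$ and a coherent family $(\nu_b)$. Since $\Lnc$ normalizes $\fr h$, the algebra $\fr h$ is the sum of $\fr u_Q$, some simple ideals of $\fr l_{\rm nc}$, and a subalgebra of $\fr c$. Let $\fr s=\bigoplus_i\fr s_i$ be the sum of the simple ideals of $\fr l_{\rm nc}$ that are \emph{not} in $\fr h$. Let $R$ be the product of $U_Q$ and the simple factors of $\Lnc$ contained in $H$. Since $L=ZL^\circ$, each simple factor of $\Lnc$ is normal in $L$. So $R$ is normal in $Q$ and acts trivially on $Y$, and $Q/R$ has Lie algebra $\fr s\oplus\fr c$.

In this section we assume that $\fr s\ne0$. Let $\chi_i$ be the highest restricted root of $\fr s_i$, let $\fr n_i$ be its root space, and let $\pr_i:\fr s_i\to\fr n_i$ be the projection. The abelian algebra $\fr n=\bigoplus_i\fr n_i$ is centralized by $U\cap L$.

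\subsection{Leafwise measures}

Let $\Omega$ be the set of points $q=(b,k,t,y)\in B\times K\times\fr a\times Y$ with $kP=\xi(b)$. Define a measure $\omega$ on $\Omega$ as follows: $b$ has law $\beta$, $k$ is uniform in its $M$-coset, $t$ is distributed by Lebesgue measure, and $y$ has law $k^{-1}\nu_b$. Put $x=ky\in X$. For $n\ge0$ define
$$k_n=(b_1\cdots b_n)^{-1}\cdot k,\quad p_n=p(b_1\cdots b_n,k_n),\quad t_n=t-\sigma(b_1\cdots b_n,k_n),\quad y_n=p_n^{-1}y,$$
and $q_n=(T^nb,k_n,t_n,y_n)$. Thus $k_ny_n=(b_1\cdots b_n)^{-1}x$. By coherence,
\begin{equation}\label{eq:product}
q\mapsto\big((b_1,\dots,b_n),q_n\big)\quad\text{carries $\omega$ to }\mu^{\otimes n}\otimes\omega_n,
\end{equation}
where $\omega_n$ is the measure built from the family $(\nu^n_b)$. For a word $a=(a_1,\dots,a_n)$ with product $g=a_1\cdots a_n$, put
$$q^a=\big(aT^nb,\ g\cdot k_n,\ t_n+\sigma(g,k_n),\ p(g,k_n)y_n\big).$$
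This is the point with the same $q_n$ as $q$ whose first $n$ letters are $a$.

The vector group $\fr n$ acts on $\Omega$ with discrete stabilizers by
$$v\cdot(b,k,t,y)=\big(b,k,t,\exp(\Ad(e^t)v)y\big),$$
and this action commutes with $q\mapsto q_n$. Let $f(q)$ be the leafwise measure of $\omega$ at $q$. It is a Radon measure on $\fr n$, defined up to a scalar, and the space of such classes is separable and metrizable. We use two standard properties \cite[\S4]{BQ11}.

\smallskip\noindent\textbf{(L1)} If $q$ and $v\cdot q$ both lie in a certain conull set, then $f(v\cdot q)$ is the translate of $f(q)$ by $-v$.

\smallskip\noindent\textbf{(L2)} Let $V(q)$ be the identity component of the stabilizer of the class $f(q)$ under translations. The conditional probability measures of $\omega$ given $(b,k,t,V(q))$ are $V(q)$-invariant. (The character by which $V(q)$ scales $f(q)$ is trivial because these measures are finite.)

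\smallskip
For fixed $(b,k,t)$, the map $q\mapsto q_n$ is an $\fr n$-equivariant isomorphism of measure spaces. So $f(q)$ is a function of $q_n$, and
\begin{equation}\label{eq:tail}
f(q^a)=f(q)\quad\text{for almost every $q$ and $a$.}
\end{equation}

Call a measurable set $\mathcal D\subset B\times X$ a \emph{tail set} if, for each $n$ and up to a null set, membership in it depends only on $(T^nb,(b_1\cdots b_n)^{-1}x)$. The $\nu_b$-measure of its slice at $b$ is then almost surely constant, by Kolmogorov's zero-one law. If the constant is positive, the normalized restrictions of the $\nu_b$ to the slices form a coherent family. We refer to this as \emph{restricting to} $\mathcal D$.

The main result of this section is the following.

\begin{proposition}\label{prop:drift}
For almost every $q$ we have $V(q)\ne0$.
\end{proposition}

\subsection{Measuring the displacement between two fibres}

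We compare points $ky$ and $khy$ of $X$, where $h\in G$ matters only modulo $R$. The group $Q$ acts on $G/R$ by conjugation and fixes the base point $o$. Near $o$ we use the coordinates
\begin{equation}\label{eq:chart}
h\in w\exp(\zeta)R,\qquad w\in U_Q^-,\quad\zeta=\sum_i\zeta_i+\zeta_c\in\fr s\oplus\fr c.
\end{equation}

\begin{lemma}\label{lem:poly}
There are finite-dimensional normed spaces $\mathcal E_i$ of polynomial maps $U\to\fr s_i$, and smooth maps $E_i:G/R\to\mathcal E_i$ vanishing at $o$, with the following properties.
\begin{enumerate}
\item[(a)] The map $E\mapsto\pr_i\circ E$ is injective on $\mathcal E_i$.
\item[(b)] For $p$ in a compact subset of $AU$ and all $h$, we have $\|E_i(p^{-1}hp)\|\le C\|E_i(h)\|$.
\item[(c)] If $h\to o$, $u$ stays in a compact subset of $U$, and $uhu^{-1}$ has coordinates $(w,\zeta)$, then $E_i(h)(u)=\zeta_i+o(\|\zeta_i\|)$.
\item[(d)] There is a non-zero polynomial $\phi\ge0$ on $U_Q^-$ such that $E_1(h)\ne0$ whenever $h$ is near $o$ and its coordinate $w$ satisfies $\phi(w)\ne0$.
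\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell(h)$ be the $L$-component of an element $h$ of the open cell $U_Q^-LU_Q$. This cell is the set where the polynomial
$$\Delta(h)=\det\big(\pr_{\fr u_Q}\circ\Ad(h)|_{\fr u_Q}\big)$$
does not vanish, and on it $\Delta(h)=\det\Ad(\ell(h))|_{\fr u_Q}$. Let $\Pi_i:\operatorname{End}(\fr s_i)\to\ad\fr s_i\cong\fr s_i$ be the projection orthogonal for the trace form. For a large integer $j$, the map
$$\Phi_i(h)=\Delta(h)^j\,\Pi_i\big(\Ad(\ell(h))|_{\fr s_i}-1\big)$$
extends to a polynomial map on $G$. It is right $R$-invariant, and $\Phi_i(\ell h\ell^{-1})=\Ad(\ell)\Phi_i(h)$ for $\ell\in L$. In the coordinates \eqref{eq:chart} we have $\Phi_i(h)=\zeta_i+o(\|\zeta_i\|)$ as $h\to o$. Put
$$E_i(h)(u)=\Phi_i(uhu^{-1}).$$
These polynomials in $u$ have bounded degree. Let $\mathcal E_i$ be their span. Property (c) is now clear.

Every $E\in\mathcal E_i$ satisfies $E(u'u)=\Ad(u')E(u)$ for $u'\in U\cap L$, so (a) follows from \eqref{eq:top}. Property (b) follows from the identity
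$$E_i(php^{-1})(u)=\Ad(e^\sigma)E_i(h)(e^{-\sigma}ue^\sigma u_0),\qquad p=e^\sigma u_0.$$

For (d), suppose that $h$ is near $o$ and $E_1(h)=0$. Then $\Ad(\ell(uhu^{-1}))$ is trivial on $\fr s_1$ for all $u\in U_Q$ near $e$. Hence $u\mapsto\Ad(\ell(uw))|_{\fr s_1}$ is constant near $e$. Since $\exp(v)w=w\exp(\Ad(w^{-1})v)$, differentiation gives $\pr_{\fr s_1}\Ad(w^{-1})\fr u_Q=0$. Let $\phi(w)$ be the sum of the squares of the matrix entries of $\pr_{\fr s_1}\Ad(w^{-1})|_{\fr u_Q}$. This polynomial is non-zero, because $\pr_{\fr s_1}[\fr u_Q^-,\fr u_Q]\ne0$ by Lemma \ref{lem:bracket}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:drift}}

The condition $V(q)=0$ depends only on $(b,x)$, defines a tail set, and is $\fr n$-invariant up to a null set. Restricting to it does not change the leafwise measures. So we may assume, for a contradiction, that $f(q)$ has discrete stabilizer almost everywhere.

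\medskip\noindent\emph{Step 1: good points.}
Let $\PP$ be the normalized restriction of $\omega$ to $\{t\in I\}$. By Lusin's theorem there are $\epsilon_0>0$ and a compact set $\mathcal K\subset\{t\in\operatorname{int}I\}$ with $\PP(\mathcal K)\ge0.999$ such that:
\begin{itemize}
\item $f$ is continuous on $\mathcal K$, and $\mathcal K$ lies in the conull set of (L1);
\item for $q\in\mathcal K$, the stabilizer of $f(q)$ has no non-zero vector of norm at most $\epsilon_0$.
\end{itemize}
Let $\PP_{q,n}$ be the measure $\mu^{\otimes n}$ on words $a$, conditioned on the $t$-coordinate of $q^a$ lying in $I$. By \eqref{eq:product}, the conditional $\PP$-law of $q$ given $q_n$ is the law of $q^a$ under $\PP_{q,n}$. For an integer $m$, consider the following conditions on $q$.
\begin{enumerate}
\item[(G1)] For every $n$, $\ \PP_{q,n}\{a:q^a\in\mathcal K\text{ and }f(q^a)=f(q)\}\ge0.9$.
\item[(G2)] The vector $t_n$ is $n$-moderate for every $n\ge n_0$.
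\item[(G3)] For every $0\le j<m$, the element $g=b_{j+1}\cdots b_m$ satisfies $u(g,k_m)\in O_0$ and $\alpha(\sigma(g,k_m))\ge-C_0$ for all positive roots $\alpha$.
\end{enumerate}
The $\sigma$-algebras generated by $q_n$ decrease with $n$. So Doob's maximal inequality and \eqref{eq:tail} show that (G1) fails with probability at most $0.01$. The same bound holds for (G2) when $n_0$ is large, by \eqref{eq:azuma}. By Lemma \ref{lem:uinf}, it holds for (G3) with a compact set $O_0$ and a constant $C_0$ independent of $m$. Call $q$ \emph{$m$-good} if it lies in $\mathcal K$ and satisfies (G1)--(G3). This has probability at least $0.96$.

We now fix a small $\epsilon>0$, to be specified at the end, and let a second parameter $\delta$ tend to $0$. Implied constants do not depend on $\delta$ or $m$.

\medskip\noindent\emph{Step 2: two nearby points in different fibres.}
We claim that there is $c_\delta>0$ such that, for every $m$, there are $m$-good points $q=(b,k,t,y)$ and $q'=(b',k',t',y')$ with these properties:
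\begin{gather}
b_j=b_j'\quad(1\le j\le m),\qquad y'=\exp(\zeta^0)y\quad\text{with }\zeta^0\in\fr l,\notag\\
\|\zeta^0\|,\ \dist(k,k'),\ \|t-t'\|,\ \dist(f(q),f(q')),\ \dist(k_m,k_m')<\delta,\label{eq:close}\\
k_m^{-1}k_m'\in wQ\quad\text{with }w\in U_Q^-,\ \phi(w)\ge c_\delta.\label{eq:generic}
\end{gather}
Partition $\mathcal K$ and $K$ into finitely many pieces, so small that \eqref{eq:close} holds whenever $q,q'$ lie in one piece of $\mathcal K$ and $k_m,k_m'$ lie in one piece of $K$. Let $N$ be the number of pairs of pieces. It depends on $\delta$ but not on $m$.

Sample $2N+2$ points of law $\PP$ that share their first $m$ letters and are conditionally independent given these letters. By Markov's inequality, with probability at least $0.9$ at least $N+1$ of them are $m$-good. Their coordinates $k_m$ are independent, each having as its law the $M$-invariant lift of $\nu_F$ to $K$. This joint law does not depend on $m$. By (R1), for a suitable $c_\delta>0$, all pairs of distinct sample points satisfy \eqref{eq:generic} with probability at least $0.9$. The claim follows from the pigeonhole principle.

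\medskip\noindent\emph{Step 3: going back in time.}
Put $h_0=k^{-1}k'\exp(\zeta^0)$ and $h_j=p_j^{-1}h_0p_j$. For $0\le j\le m$,
\begin{equation}\label{eq:hj}
k_j'y_j'=k_jh_jy_j,\qquad h_j=k_j^{-1}k_j'\cdot(p_j')^{-1}\exp(\zeta^0)p_j.
\end{equation}
Apply Lemma \ref{lem:stable} to $k_m$ and $k_m'$, using (G3). Together with $\|t-t'\|<\delta$, it gives
\begin{equation}\label{eq:frames}
\dist(k_j,k_j')+\|t_j-t_j'\|=O(\delta)\qquad(0\le j\le m).
\end{equation}
In the group $Q/\Lnc U_Q$, the image of $U$ is trivial and the image of $A$ is central. So \eqref{eq:hj} and \eqref{eq:frames} show that $h_j$ is within $O(\delta)$ of the base point of $G/\Lnc U_Q$. In particular, whenever $h_j$ lies in the chart \eqref{eq:chart}, its coordinates $w$ and $\zeta_c$ are $O(\delta)$.

To control the other coordinates, put
$$\rho_j=\max_ie^{-\chi_i(t_j)}\|E_i(h_j)\|.$$
Then $\rho_0=O(\delta)$, and $\rho_{j+1}\le C_1\rho_j$ by Lemma \ref{lem:poly}(b), for some $C_1>1$. Let $n$ be the first index with $\rho_n\ge\epsilon$, or $n=m$ if there is no such index up to $m$. By (G2) we have $e^{\chi_i(t_j)}\le Ce^{-cj}$. Therefore
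$$\|E_i(h_j)\|\le Ce^{-cj}\min(C_1^j\delta,\epsilon)\qquad(j\le n),$$
and the right side tends to $0$ with $\delta$, uniformly in $j$. By Lemma \ref{lem:poly}(c) with $u=e$, this also bounds the coordinates $\zeta_i$ of $h_j$, as long as $h_j$ is in a small fixed chart. Each $h_{j+1}$ is the conjugate of $h_j$ by an element of a fixed compact set. So, by induction on $j$, the points $h_j$ with $j\le n$ stay in the chart and tend to $o$ uniformly as $\delta\to0$.

Suppose that $n=m$. By \eqref{eq:generic}, Lemma \ref{lem:poly}(d) and compactness, $\|E_1(h_m)\|$ is bounded below by a positive number depending only on $\delta$. Since $e^{-\chi_1(t_m)}\ge ce^{cm}$, we get $\rho_m>C_1\epsilon$ for large $m$, which is impossible. Choose $m=m(\delta)$ this large. Then $n<m$, and as $\delta\to0$,
\begin{equation}\label{eq:cross}
\epsilon\le\rho_n\le C_1\epsilon,\qquad n\to\infty,\qquad h_n\to o.
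\end{equation}

\medskip\noindent\emph{Step 4: going forward along another word.}
Let $i_0$ be an index attaining the maximum in $\rho_n$. Choose a word $a$ with law $\PP_{q,n}$, let $g$ be its product, and write $p=p(g,k_n)=e^\sigma u$. For small $\delta$, the following events have probabilities at least $0.9$, $0.8$ and $0.9$ respectively.
\begin{enumerate}
\item We have $q^a\in\mathcal K$ and $f(q^a)=f(q)$. This is (G1) for $q$.
\item If the $t$-coordinate of $q'^a$ is in $I$, then $q'^a\in\mathcal K$ and $f(q'^a)=f(q')$. This follows from (G1) for $q'$, because $\varpi_n(k_n',t_n')\le2\varpi_n(k_n,t_n)$ by \eqref{eq:ratio} and \eqref{eq:frames}.
\item We have $u\in O$ and $\|\pr_{i_0}E_{i_0}(h_n)(u)\|\ge c\|E_{i_0}(h_n)\|$. This is Lemma \ref{lem:angles} with Lemma \ref{lem:poly}(a). The compact set $O$ and the constant $c$ do not depend on $\epsilon$ or $\delta$.
\end{enumerate}
Fix a word $a$ for which all three hold. Since $t_n+\sigma\in I$, (G2) shows that $\alpha(\sigma)\to\infty$ for every positive root $\alpha$. By Lemma \ref{lem:stable} and \eqref{eq:frames}, the $k$- and $t$-coordinates of $q^a$ and $q'^a$ differ by $O(\delta)$. So the $t$-coordinate of $q'^a$ is in $I$, and $q'^a\in\mathcal K$.

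By \eqref{eq:hj}, the points of $X$ attached to $q^a$ and $q'^a$ are
$$(g\cdot k_n)(py_n)\qquad\text{and}\qquad(g\cdot k_n)(ph_np^{-1})(py_n).$$
Let $(w,\zeta)$ be the coordinates of $uh_nu^{-1}$. They tend to $(e,0)$, and
$$ph_np^{-1}\in(e^\sigma we^{-\sigma})\exp\Big(\sum_i\Ad(e^\sigma)\zeta_i+\zeta_c\Big)R.$$
Here $e^\sigma we^{-\sigma}\to e$ and $\zeta_c\to0$. Since $\chi_i$ is the highest root of $\fr s_i$, Lemma \ref{lem:poly}(c) gives
$$\Ad(e^\sigma)\zeta_i=e^{\chi_i(\sigma)}\Big(\pr_iE_i(h_n)(u)+o(\|E_i(h_n)\|)\Big).$$
The number $e^{\chi_i(\sigma)}$ is comparable to $e^{-\chi_i(t_n)}$. By \eqref{eq:cross} and the third event, along a subsequence $ph_np^{-1}R$ converges to $\exp(v)R$, where $v\in\fr n$ and $0<\|v\|\le C\epsilon$. The constant $C$ does not depend on $\epsilon$.

Pass to a further subsequence along which $q^a$ and $q'^a$ converge in $\mathcal K$. Their first $n$ letters agree and $n\to\infty$, so the limits have the form
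$$q_*=(b_*,k_*,t_*,y_*),\qquad q_*'=(b_*,k_*,t_*,\exp(v)y_*).$$
By \eqref{eq:close} and the continuity of $f$ on $\mathcal K$, we have $f(q_*)=f(q'_*)$. By (L1), the non-zero vector $\Ad(e^{-t_*})v$ stabilizes $f(q_*)$. Its norm is at most $\epsilon_0$ if $\epsilon$ was chosen small enough. This contradicts the choice of $\mathcal K$. \qed

\section{Proof of Theorem \ref{thm:inv}: the $Q^\circ$-invariance of the limit measures}\label{sec:inv}

\subsection{The case $\fr s=0$}\label{sec:isom}

Here $Q$ acts on $Y$ through $Q/\Lnc U_Q$. This group is the product of a compact group and the central image of $A$, so it has a bi-invariant metric. The induced metric on $Y$ is $Q$-invariant, and each group element moves points by at most its distance from $e$. We give the probability measures on $Y$ the corresponding Prokhorov metric. As $Q^\circ=Z^\circ\Lnc U_Q$, it suffices to prove invariance under $Z^\circ$.

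For $\gamma\in G$ with $\gamma P=\xi(b)$, put $\lambda_n(b,\gamma)=\gamma^{-1}\nu^n_b$. This is a measure on $Y$, and it depends only on $\gamma U$.

\begin{lemma}\label{lem:holonomy}
Let $b,b',a$ be independent with law $\beta$. Choose $\gamma\in G$ and $w\in U^-$ with $\gamma P=\xi(b)$, $\gamma P^-=\eta(a)$ and $\gamma wP=\xi(b')$. Then
$$\dist\big(\lambda_n(b,\gamma),\lambda_n(b',\gamma w)\big)\to0\quad\text{in probability}.$$
\end{lemma}

\begin{proof}
By (R1), such $\gamma$ and $w$ exist almost surely. The element $\gamma$ is determined up to $Z$, which acts isometrically. So we may take $\gamma=ku_\infty^{-1}$, where $kP=\xi(b)$, in the notation of Lemma \ref{lem:uinf}. Put $\kappa_n=g_n\cdot k$. Since $u_nu_\infty^{-1}\to e$ and $e^{\sigma_n}$ contracts $U^-$,
$$g_n\gamma\in\kappa_ne^{\sigma_n}U,\qquad g_n\gamma w\in\kappa_n\varepsilon_ne^{\sigma_n}U,$$
where $\varepsilon_n\to e$ almost surely. Let $b^{(n)}=(a_n,\dots,a_1,b_1,b_2,\dots)$, and define $b'^{(n)}$ similarly. Coherence gives
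\begin{equation}\label{eq:transport}
\nu_{b^{(n)}}=\kappa_ne^{\sigma_n}\lambda_n(b,\gamma),\qquad\nu_{b'^{(n)}}=\kappa_n\varepsilon_ne^{\sigma_n}\lambda_n(b',\gamma w).
\end{equation}
The sequences $b^{(n)}$ and $b'^{(n)}$ have law $\beta$ and share their first $n$ letters. A measurable function on $B$ is a limit in probability of functions of finitely many letters. So the two random measures in \eqref{eq:transport} have a fixed law, and their distance tends to $0$ in probability. By tightness of that law and compactness of $K$, the distance between $e^{\sigma_n}\lambda_n(b,\gamma)$ and $e^{\sigma_n}\lambda_n(b',\gamma w)$ also tends to $0$ in probability. Finally, $e^{\sigma_n}$ is an isometry.
\end{proof}

Let $a'$ be a fourth independent sequence, and write $\eta(a')=\gamma uP^-$ with $u\in U$. Almost surely $u^{-1}w=w'zu'$ with $w'\in U^-$, $u'\in U$ and $z=z(u,w)\in Z$. Then $\gamma wU=\gamma uw'zU$. Apply the lemma once with $a$ and the frame $\gamma$, and once with $a'$ and the frame $\gamma uz$. Writing $\approx$ when the distance tends to $0$ in probability, we obtain
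$$\lambda_n(b,\gamma)\approx\lambda_n(b',\gamma w)=\lambda_n(b',\gamma uw'z)\approx\lambda_n(b,\gamma uz)=z^{-1}\lambda_n(b,\gamma).$$

Define $\Psi_n(z)=\dist(z\lambda_n(b,\gamma),\lambda_n(b,\gamma))$ for $z\in Z$, with $\gamma=ku_\infty^{-1}$. These functions are symmetric, subadditive and uniformly Lipschitz. Pass to a subsequence along which $\Psi_n(z(u,w))\to0$ almost surely, and fix a typical pair $(b,a)$. Let $\Psi$ be any locally uniform limit of the $\Psi_n$ along this subsequence.

The zero set $Z_\Psi$ of $\Psi$ is a closed subgroup of $Z$, hence an analytic submanifold. It contains $z(u,w)$ for almost every $(a',b')$. By continuity, it contains $z(u,w)$ for all $(u,w)$ near $(e,e)$ with $\gamma uP^-\in\supp\nu_F^-$ and $\gamma wP\in\supp\nu_F$. The pair $(e,e)$ itself satisfies these conditions. Applying Lemma \ref{lem:analytic} in each variable, we get $z(u,w)\in Z_\Psi$ for all $(u,w)$ near $(e,e)$. For $v\in\fr u$ and $v'\in\fr u^-$,
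$$z(e^{sv},e^{sv'})=\exp\big(-s^2\pr_{\fr z}[v,v']+O(s^3)\big).$$
By Lemma \ref{lem:bracket} for the parabolic $P$, it follows that $Z_\Psi\supset Z^\circ$.

Let $Z_1$ be the product of $M^\circ$ and the unit ball of $A$. We have shown that $\sup_{Z_1}\Psi_n\to0$ almost surely along the subsequence. Since $A$ acts centrally, \eqref{eq:transport} shows that $\sup_{Z_1}\Psi_n=\psi(b^{(n)})$, where
$$\psi(b)=\sup_{z\in Z_1}\dist(zk^{-1}\nu_b,k^{-1}\nu_b),\qquad kP=\xi(b).$$
The law of $\psi(b^{(n)})$ does not depend on $n$. Hence $\psi=0$ almost everywhere, which proves the theorem when $\fr s=0$.

\subsection{Invariance under a simple factor}

Now let $\fr s\ne0$. Give $\fr s\oplus\fr c$ the inner product coming from the Cartan involution; $Q$ acts on $\fr c$ by isometries. Decompose the exterior algebra of $\fr s\oplus\fr c$ as the sum of its $\Lnc$-fixed vectors and their invariant complement $W$. We write $v^W$ for the component of $v$ in $W$.

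\begin{lemma}\label{lem:rigid}
There is $\epsilon>0$ with the following property. Let $\fr f\subset\fr s\oplus\fr c$ be a subalgebra with $\fr f\cap\fr s\ne0$, and let $v$ generate its top exterior power. If $\|v^W\|\le\epsilon\|v\|$, then $\fr f$ contains some $\fr s_i$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples $\fr f_j$ converging to an $\Lnc$-invariant subspace $\fr f_\infty$. This subspace meets $\fr s$ non-trivially, so it contains some $\fr s_i$. Choose $\zeta\in\fr a\cap\fr s_i$ on which no root of $\fr s_i$ vanishes, and choose $\zeta^j\in\fr f_j$ tending to $\zeta$. Let $\Pi^j$ be the spectral projection of $\ad\zeta^j$ for the eigenvalues outside a small fixed disc about $0$. It preserves $\fr f_j$. For large $j$ its image lies in $\fr s_i$, since $\ad\zeta^j\to0$ on the complementary ideal. The $\Pi^j$ converge to the projection onto the sum of the root spaces of $\fr s_i$. So $\fr f_j\cap\fr s_i$ contains vectors converging to a basis of this sum. That basis generates $\fr s_i$, and generating is an open condition. Hence $\fr f_j\supset\fr s_i$ for large $j$, a contradiction.
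\end{proof}

Let $S_i\subset L$ be the connected subgroup with Lie algebra $\fr s_i$.

\begin{proposition}\label{prop:factor}
The family $(\nu_b)$ is a finite convex combination of coherent families, for each of which there is an index $i$ such that almost all the measures $k^{-1}\nu_b$ are $S_i$-invariant.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:drift} and (L2), the conditional measures of $k^{-1}\nu_b$ given $V(q)$ are invariant under the non-trivial unipotent group $\exp(\Ad(e^t)V(q))$. Let $\lambda(q)$ be the ergodic component at $y$. The measure $k\lambda(q)$ depends only on $(b,x)$. The same construction for the family $(\nu^n_b)$ gives measures $\lambda^n$ with
\begin{equation}\label{eq:components}
\lambda(q)=p_n\lambda^n(q_n).
\end{equation}

Let $H_y$ be the stabilizer of $y$ in $Q/R$. Its Lie algebra $\fr h_y$ lies in $\fr c$, so it is constant along $\Lnc$-orbits. Hence $\lambda(q)$ is carried by the orbit of $y$ under the normalizer $N_y$ of $\fr h_y$. This orbit is the quotient of the Lie group $N_y/H_y^\circ$ by a discrete subgroup. Ratner's theorem \cite{Rat} says that, on such a quotient, an ergodic invariant probability measure for a connected unipotent subgroup is the invariant measure on a closed orbit of its stabilizer. So $\lambda(q)$ is the invariant probability measure on $Fy$, where $F\supset H_y^\circ$ is the identity component of the stabilizer of $\lambda(q)$ in $Q/R$. Its Lie algebra $\fr f$ meets $\fr s$ non-trivially.

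The inner product on $\fr f/\fr h_y$ normalizes a Haar measure on $F/H_y^\circ$, and hence a volume on $Fy$. Let $v(q)$ be the generator of the top exterior power of $\fr f$, defined up to sign, whose norm is the total volume of $Fy$. This volume is bounded below when $y$ lies in a compact set, because $\zeta\mapsto\exp(\zeta)y$ is then injective on a ball of fixed radius in $\fr h_y^\perp$. Let $v_n$ and $\fr f_n$ be the corresponding objects for $\lambda^n(q_n)$. Since $Q$ acts isometrically on $\fr c\supset\fr h_y$, \eqref{eq:components} gives
$$v(q)=\pm\Ad(p_n)v_n,\qquad\fr f=\Ad(p_n)\fr f_n.$$

These vectors do not depend on $t$, so we may disregard that coordinate. By \eqref{eq:product}, the word $(b_1,\dots,b_n)$ is independent of $(k_n,v_n)$. Lemma \ref{lem:expand} therefore gives $\|v(q)^W\|\ge e^{cn}\|v_n^W\|$ with probability tending to $1$. Thus $v_n^W\to0$ in probability. By condition (iii) in the definition of coherence, the points $y_n$ are tight, so $\|v_n\|^{-1}$ is bounded in probability. By Lemma \ref{lem:rigid}, with probability tending to $1$ the algebra $\fr f_n$ contains some $\fr s_i$, and then so does $\fr f$.

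Hence almost every $\lambda(q)$ is invariant under some $S_i$. Let $i(q)$ be the least such index. By \eqref{eq:components}, its level sets are tail sets. They are also unions of ergodic components. Restricting to them gives the required families.
\end{proof}

\subsection{Conclusion of the proof}

We argue by induction on $\dim Y$. The case $\fr s=0$ was settled in \S\ref{sec:isom}. Otherwise, by Proposition \ref{prop:factor}, we may assume that the measures $k^{-1}\nu_b$ are $S_i$-invariant for one index $i$. Let $H'$ be the closure of $S_iH$. It is admissible and has larger dimension than $H$. The image of $(\nu_b)$ in $G/H'$ is coherent, so by induction the image $\lambda'$ of $k^{-1}\nu_b$ in $Q/H'$ is $Q^\circ$-invariant.

We claim that an $S_i$-invariant probability measure $\lambda_0$ on $H'/H$ is $H'$-invariant. Work modulo $U_Q$, so that $S_i$ is normal in $H'$. Lift $\lambda_0$ to a Radon measure on $H'$, using a Haar measure of $H$. The lift is left $S_i$-invariant, and right translations by $H$ multiply it by constants. Since $S_i$ is normal and unimodular, the lift is also right $S_i$-invariant. So right translations by the dense subgroup $S_iH$, and hence by all of $H'$, multiply it by constants. The lift is therefore a Haar measure times a character. It follows that left translations by $H'$ multiply $\lambda_0$ by constants, and these equal $1$ because $\lambda_0$ is finite. This proves the claim, and shows that $\lambda_0$ is unique.

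The conditional measures of $k^{-1}\nu_b$ on the fibres of $Q/H\to Q/H'$ are $S_i$-invariant. By the claim,
$$k^{-1}\nu_b=\int_{Q/H'}g\lambda_0\,d\lambda'(gH').$$
This measure is $Q^\circ$-invariant, because $\lambda'$ is. \qed

\section{Proof of Theorems \ref{thm:class}, \ref{thm:equi} and \ref{thm:lattices}: the limiting measure on $G/H$}\label{sec:main}

We first record how coherent families arise. Let $(\nu^{(n)})_{n\ge0}$ be a tight sequence of probability measures on $X$ with $\mu*\nu^{(n+1)}=\nu^{(n)}$, each projecting to the Furstenberg measure on $G/Q$. By the martingale convergence theorem, the limits
\begin{equation}\label{eq:limits}
\nu^n_b=\lim_{j\to\infty}b_1\cdots b_j\,\nu^{(n+j)}
\end{equation}
exist almost surely and have average $\nu^{(n)}$. In particular they are probability measures. By (R1), the family $\nu_b=\nu^0_b$ is coherent. A stationary measure gives such a sequence, namely the constant one.

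\begin{proof}[Proof of Theorem \ref{thm:class}]
If $H$ has finite covolume in $Q$, the natural lift is stationary. Conversely, let $\nu$ be a stationary measure on $G/H$, and let $J\ne G$ be the Zariski closure of $H$. By Chevalley's theorem, $G/J$ is a $G$-orbit in the projective space of a representation. By \cite{BQ14}, every ergodic stationary measure on such a projective space is carried by a compact $G$-orbit. So $G/J$ is compact. The connected triangular group $AU$ then has a fixed point in it, and after conjugation $AU\subset J$.

Lemma \ref{lem:AU} gives a proper parabolic subgroup $Q$ with $\Lnc AU\subset J\subset Q$. The closure $H_1$ of $HU_Q$ is admissible. Apply Theorem \ref{thm:inv} to the image of $\nu$ in $G/H_1$. It shows that $Q/H_1$ carries a $Q^\circ$-invariant probability measure. Averaging over the finite group $Q/Q^\circ$, we see that $H_1$ has finite covolume in $Q$. By Lemma \ref{lem:radical}, $H=H_1$. This proves part 1.

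For part 2, let $H$ have finite covolume in $Q$, where we may assume that $Q\supset P$. By Lemma \ref{lem:borel}, $H$ is admissible. Let $N$ be the number of components of $Y$. Every $Q^\circ$-invariant probability measure on $Y$ is at most $Nm_Y$. So Theorem \ref{thm:inv} shows that every stationary measure satisfies $\nu\le N\tilde\nu$. Distinct ergodic stationary measures are mutually singular. Hence there are at most $N$ of them, and each occurs in the ergodic decomposition of $\tilde\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Uniqueness follows from Theorem \ref{thm:class}. Let $n_j\to\infty$ and let $x_j$ lie in a compact set. By Proposition \ref{prop:tight} and a diagonal argument, we may assume that for each $n$ the measures $\mu^{*(n_j-n)}*\delta_{x_j}$ converge to a probability measure $\nu^{(n)}$, and that these limits form a tight set. They satisfy $\mu*\nu^{(n+1)}=\nu^{(n)}$, and by (R1) they project to the Furstenberg measure. Apply Theorem \ref{thm:inv} to the family \eqref{eq:limits}. Since $Y$ is connected, it gives $k^{-1}\nu_b=m_Y$, and hence $\nu^{(0)}=\tilde\nu$. This proves the second assertion.

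By Breiman's law of large numbers \cite{BQ16}, almost surely every weak-$*$ limit $\nu$ of the empirical measures satisfies $\mu*\nu=\nu$. By Proposition \ref{prop:tight}, these limits are probability measures. So they equal $\tilde\nu$, which is the third assertion.

Finally, let $\Gamma$ be a Zariski dense subsemigroup. It contains a finite set generating a Zariski dense subgroup; let $\mu$ be uniform on this set. Then $\overline{\Gamma x}$ contains $\supp\tilde\nu$, which is a union of fibres. So the set of points of $G/Q$ whose whole fibre lies in $\overline{\Gamma x}$ is non-empty. It is closed and $\Gamma$-invariant, and therefore contains the limit set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattices} and Corollary \ref{cor:shapes}]
Take $G=\SL(d,\R)$ and let $Q$ be the stabilizer of an $r$-plane. The fibre $X_r$ is connected and has finite $Q$-invariant volume. So Theorem \ref{thm:equi} gives Theorem \ref{thm:lattices} and the first part of the corollary.

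For the second part, apply Theorem \ref{thm:equi} to the space of pairs consisting of a homothety class of lattices in an $r$-plane $V$ and a homothety class of lattices in $\R^d/V$. Its fibre is $X_r\times X_{d-r}$. Start from the pair $(\Lambda,\Z^d/\Lambda)$. The lattice $\Z^d\cap(g\Lambda)^\perp$ is dual to $\Z^d/g\Lambda$, and duality preserves $m_{d-r}$.
\end{proof}

\appendix

\section{Lemmas on parabolic subgroups}\label{app:alg}

\begin{lemma}\label{lem:bracket}
For a proper parabolic subgroup $Q$, the projection of $[\fr u_Q,\fr u_Q^-]$ to $\fr l$ is all of $\fr l$.
\end{lemma}

\begin{proof}
The Killing form is non-degenerate on $\fr l$ and pairs $\fr u_Q$ with $\fr u_Q^-$. So an element of $\fr l$ orthogonal to $[\fr u_Q,\fr u_Q^-]$ centralizes $\fr u_Q$ and $\fr u_Q^-$. These two algebras generate a non-zero ideal, which is $\fr g$. The element is therefore zero.
\end{proof}

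The next lemma is well known; compare \cite{Wit}.

\begin{lemma}\label{lem:AU}
If $J\ne G$ is an algebraic subgroup containing $AU$, then $\Lnc AU\subset J\subset Q$ for some proper parabolic subgroup $Q\supset P$.
\end{lemma}

\begin{proof}
The algebra $\fr j$ is the sum of its intersections with the weight spaces of $\fr a$. If $\alpha>0$ and $0\ne v\in\fr j\cap\fr g_{-\alpha}$, then $(\ad v)^2\fr g_\alpha=\fr g_{-\alpha}$ by the representation theory of $\fr{sl}_2$. So $\fr j$ contains each root space that it meets non-trivially. It follows that $\fr q=\fr j+\fr m$ is a parabolic subalgebra, and that $\fr j\supset\fr l_{\rm nc}\oplus\fr u_Q$. In particular $\fr q\ne\fr g$. The nilpotent elements of the radical of $\fr j$ form $\fr u_Q$. So $J$ normalizes $\fr u_Q$ and lies in $Q$.
\end{proof}

\begin{lemma}\label{lem:radical}
Let $H$ be a closed subgroup whose Zariski closure $J$ satisfies $\Lnc AU\subset J\subset Q$. Suppose that $\overline{HU_Q}$ has finite covolume in $Q$. Then $U_Q\subset H$, and the image of $H$ in $\Aut(\fr s)$ is discrete.
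\end{lemma}

\begin{proof}
The group $H^\circ$ is normal in $J$. Put $H_0=H\cap J^\circ$ and $\bar J=J^\circ/H^\circ$, and let $\mathcal R$ be the radical of $\bar J$. The group $H_0/H^\circ$ is discrete in $\bar J$. By Auslander's theorem \cite[Theorem 8.24]{Rag}, the closure of its image in $\bar J/\mathcal R$ has solvable identity component. By Zariski density, the Lie algebra of this component is an ideal of a semisimple algebra, so it is zero. Thus the image of $H_0$ in $\bar J/\mathcal R$ is discrete. Once $U_Q\subset H$ is known, the second assertion follows, because $\bar J/\mathcal R$ acts on $\fr s$ with compact kernel.

Choose $a\in A_Q$ contracting $\fr u_Q$. It preserves a finite measure on $Q/\overline{HU_Q}$ and commutes with the transitive action of $L$. By Poincar\'e recurrence, every point is recurrent under $a$. So $H$ contains elements $g_j=\ell_ja^{n_j}u_j$ with $\ell_j\to e$ in $L$, $n_j\to\infty$ and $u_j\in U_Q$. For large $j$, the element $g=g_j$ lies in $H_0$. Its image in $\bar J/\mathcal R$ is that of $\ell_j$, and so is trivial by discreteness. Its $L$-component contracts $\fr u_Q$, so $g$ is conjugate to this component under $U_Q$. After conjugating $H$, we may assume that $g\in L$.

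Since $A_Q$ normalizes $\fr h$, we have $\fr h=(\fr h\cap\fr l)\oplus(\fr h\cap\fr u_Q)$. Put $U_H=\exp(\fr h\cap\fr u_Q)$. Then $\bar J=\bar L\ltimes(U_Q/U_H)$, where $\bar L$ is connected with reductive Lie algebra. The image $\bar g$ of $g$ lies in the radical of $\bar L$, and so is central in $\bar L$. For $h=\ell u\in H_0$, it follows that $\bar g^j\bar h\bar g^{-j}\to\bar\ell$. This sequence lies in a discrete group, so $\bar u=e$. Hence $H_0$ lies in the algebraic group $(J\cap L)U_H$. Zariski density gives $U_H=U_Q$.
\end{proof}

\begin{lemma}\label{lem:borel}
A closed subgroup $H$ of finite covolume in $Q$ is admissible and satisfies the hypotheses of Lemma \ref{lem:radical}.
\end{lemma}

\begin{proof}
This is Borel's density argument. Let $J$ be the Zariski closure of $H$, and realize $Q/J$ as an orbit in a projective space. It carries a finite invariant measure of full support. For a unipotent element or an element of $A$, every recurrent point of the projective space is fixed. So these elements lie in $J$, and $\Lnc AU\subset J$. Now Lemma \ref{lem:radical} gives $U_Q\subset H$.
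\end{proof}

\section{Non-escape of mass}\label{app:height}

\begin{proposition}\label{prop:tight}
Let $H$ have finite covolume in $Q$. For every compact set $X_0\subset X$, the measures $\mu^{*n}*\delta_x$, with $n\ge0$ and $x\in X_0$, form a tight set. For every $x$, the empirical measures of the walk started at $x$ are almost surely tight.
\end{proposition}

\begin{proof}
We adapt the height functions of Eskin and Margulis \cite{EM}.

\smallskip\noindent\emph{Reduction to a lattice.}
Let $S$ and $Q'$ be the image and kernel of $Q\to\Aut(\fr s)$, and let $\Lambda$ be the image of $H$. By Lemmas \ref{lem:radical} and \ref{lem:borel}, $\Lambda$ is discrete. So both $S/\Lambda$ and $Q'H/H$ have finite invariant volume \cite[Lemma 1.6]{Rag}. The group $Q'/R$ has a bi-invariant metric and acts transitively on $Q'H/H$, so this space is compact. Hence $Y\to S/\Lambda$ is proper. If $\fr s=0$, then $X$ is compact and there is nothing to prove.

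Let $\Lambda_y\subset S$ be the stabilizer of the image of $y\in Y$. We use two classical facts.
\begin{itemize}
\item There is a neighbourhood of $e$ in $S$ whose intersection with any conjugate of $\Lambda$ generates a unipotent group \cite[Theorem 8.16 and Corollary 11.18]{Rag}. Let $\Delta_y\subset\Lambda_y$ be the group obtained in this way.
\item There is an integer $D\ge1$, depending only on $\dim\fr s$, such that for every unipotent subgroup $\Delta\subset S$, the $\Z$-span $\Sigma(\Delta)$ of $\log\Delta$ satisfies $D\Sigma(\Delta)\subset\log\Delta$ \cite[Chapter 6]{Seg}. In particular $\Sigma(\Delta)$ is discrete when $\Delta$ is.
\end{itemize}

\noindent\emph{The height function.}
Put $s=\dim\fr s$ and $\tau(i)=i(2s-i)$. Let $\mathcal N_y$ be the set of non-zero vectors $v=v_1\wedge\dots\wedge v_i$ such that the elements $\exp v_j$ generate a unipotent subgroup of $\Lambda_y$. We include $v=1$, of degree $0$. For a small $\epsilon>0$, define
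$$\Theta(y)=\sup_{v\in\mathcal N_y}\epsilon^{\tau(\deg v)}\|v\|^{-1}\ge1.$$
This is finite by Minkowski's theorem, and $\log\Theta$ is Lipschitz. It is proper, because $\Lambda_y$ contains arbitrarily small non-trivial elements as $y\to\infty$. It extends to a proper function on $X$ by $\Theta(ky)=\Theta(y)$, and then $\Theta(gky)=\Theta(p(g,k)y)$. If $\Delta\subset\Lambda_y$ is unipotent and $\Sigma\subset\Sigma(\Delta)$ has rank $i$, then
\begin{equation}\label{eq:sublattice}
\Theta(y)\ge D^{-i}\epsilon^{\tau(i)}/\cov(\Sigma).
\end{equation}

Given $\kappa>1$, call $v\in\mathcal N_y$ \emph{dominant} if $\epsilon^{\tau(\deg v)}\|v\|^{-1}\ge\Theta(y)/\kappa$. We claim that, if $\epsilon$ is small in terms of $\kappa$, all dominant vectors of a given degree $i\ge1$ are proportional.

Let $v=v_1\wedge\dots\wedge v_i$ be dominant, and take a reduced basis of the lattice $\Sigma_v$ spanned by the $v_j$. Apply \eqref{eq:sublattice} to the sublattice obtained by dropping the longest basis vector. Since $\tau(i)-\tau(i-1)\ge1$, that vector has length $O(\kappa\epsilon)$. So $D\Sigma_v\subset\Sigma(\Delta_y)$ when $\epsilon$ is small. Now let $v,v'$ be dominant, of degree $i$, and not proportional. Put $\Sigma=D\Sigma_v$ and $\Sigma'=D\Sigma_{v'}$. The subgroups $\Sigma\cap\Sigma'$ and $\Sigma+\Sigma'$ of $\Sigma(\Delta_y)$ have ranks $i-j$ and $i+j$ for some $j\ge1$, and
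$$\cov(\Sigma\cap\Sigma')\cov(\Sigma+\Sigma')\le\cov(\Sigma)\cov(\Sigma').$$
As $\tau(i-j)+\tau(i+j)=2\tau(i)-2j^2$, \eqref{eq:sublattice} gives $\Theta(y)^2\ge c\,\epsilon^{-2}\kappa^{-2}\Theta(y)^2$. This is false for small $\epsilon$, which proves the claim.

\smallskip\noindent\emph{The contraction inequality.}
A vector $v\in\mathcal N_y$ of positive degree is contracted to $0$ by some element of $S^\circ$. So it lies in the module $W$ of Section \ref{sec:inv}. By Lemma \ref{lem:expand} and the compactness of $\supp\mu$, there is $N_0$ such that
$$\int\log\frac{\|p(g,k)v\|}{\|v\|}\,d\mu^{*N_0}(g)\ge1\qquad(k\in K,\ 0\ne v\in W).$$
The integrand is uniformly bounded. So for a small $\delta>0$, the mean of $\|p(g,k)v\|^{-\delta}$ is at most $(1-\delta/2)\|v\|^{-\delta}$. Iterating with the cocycle relation, we find $N$ such that
$$\int\|p(g,k)v\|^{-\delta}\,d\mu^{*N}(g)\le\frac1{2s}\|v\|^{-\delta}\qquad(k\in K,\ 0\ne v\in W).$$
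Choose $\kappa$ so that the operators $p(g,k)^{\pm1}$, for $g\in\supp\mu^{*N}$, have norm at most $\kappa^{1/3}$ on the exterior algebra. Then choose $\epsilon$ as in the claim. Only vectors dominant at $y$ contribute to $\Theta(p(g,k)y)$, and in each degree only the shortest one matters. Summing over the degrees gives
\begin{equation}\label{eq:margulis}
\int\Theta(gx)^\delta\,d\mu^{*N}(g)\le\tfrac12\Theta(x)^\delta+1\qquad(x\in X).
\end{equation}

Let $x_n$ be the walk started at $x$. By \eqref{eq:margulis}, the expectation of $\Theta(x_n)^\delta$ is bounded, uniformly in $n$ and for $x\in X_0$. This is the first assertion. For the second, put $\varphi=\Theta^{\delta/2}$ and $\bar\varphi(x)=\int\varphi(gx)\,d\mu^{*N}(g)$. By \eqref{eq:margulis} and the Cauchy--Schwarz inequality, $\bar\varphi\le\frac34\varphi+1$. The variables $\varphi(x_{n+N})-\bar\varphi(x_n)$ split into $N$ martingale difference sequences bounded in $L^2$, so their averages tend to $0$ almost surely. Therefore $\limsup_n\frac1n\sum_{j\le n}\varphi(x_j)\le4$, and the empirical measures are tight.
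\end{proof}

\end{document}
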